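\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{technique}{Technique}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tmf}{\mathrm{tmf}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\af}{af}
\DeclareMathOperator{\tp}{top}

\title[Families of bounded Adams filtration]{Multi-parameter families of bounded Adams filtration in the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

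\begin{abstract}
For every prime $p$ and every $r$, we construct an $r$-parameter family of nonzero elements of Adams filtration at most $3r+1$ in the $p$-primary stable stems. It follows that the number of stems up to $N$ containing an element of filtration at most $s$ is $(\log N)^{\Theta(s)}$. For large $r$, the families are invisible to $\tmf$ and to any prescribed chromatic height. We also prove that every element which is not simple $\eta$-torsion has nonzero product with all but finitely many of Mahowald's classes $\eta_j$, together with an odd-primary analogue.
\end{abstract}

\maketitle

\section{Introduction}

The best understood infinite families in the stable homotopy groups of spheres are periodic. They begin with the image of $J$ \cite{Ada66}, and they include the $192$-periodic families obtained from topological modular forms by Behrens--Mahowald--Quigley \cite{BMQ23}, Bhattacharya--Bobkova--Quigley \cite{BBQ24}, Bobkova--Quigley \cite{BQ24}, and Carrick--Davies \cite{CD25}. Each of these is built by iterating a self-map. It therefore belongs to one chromatic height, and its Adams filtration tends to infinity.

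Families whose Adams filtration stays bounded are much rarer. The Doomsday Conjecture asserted that there are none (see \cite{Min95}). Mahowald \cite{Mah77} refuted it at the prime $2$ with classes $\eta_j$ detected by $h_1h_j$. R.~Cohen \cite{Coh81} did so at odd primes with classes detected by $h_0b_{j-1}$, which we call $\zeta_j$. Other examples followed, such as Bruner's family $h_2h_j^2$; see \cite{HK99}. These families are shown to be nonzero by inspecting the first few lines of the Adams spectral sequence. In this paper we give a detection method which works on every line.

Fix a prime $p$ and put $q=2p-2$. Let $t_j$ be the internal degree of $h_j$, so that $t_j=2^j$ if $p=2$ and $t_j=qp^j$ if $p$ is odd. A sequence $I=(j_1,\dots,j_r)$ is \emph{$C$-separated} if $j_1\geq C$ and $j_{i+1}-j_i\geq C$ for all $i$. We write $t_I=t_{j_1}+\dots+t_{j_r}$, and we write $\af(y)$ for the Adams filtration of $y$.

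\begin{thmx}\label{MT}
For every prime $p$ and every $r\geq1$, there are integers $k$ and $C$ with the following property. For each $C$-separated sequence $I$ of length $r$, there is a nonzero $p$-primary element $\omega_I\in\pi_{t_I+k}S$ with
\[
\af(\omega_I)\leq 2r+\Big\lfloor\frac{r}{p-1}\Big\rfloor+1 .
\]
If $r$ is large enough in terms of $p$ and $n$, then every $\omega_I$ maps to zero in the $E(n)$-local sphere $L_nS$. In particular, for large $r$ the $\tmf$-Hurewicz image of $\omega_I$ is trivial.
\end{thmx}

Thus the lower part of the Adams $E_\infty$-page has the same type of growth as the May $E_1$-page.

\begin{corollary}\label{cor:growth}
Fix $p$ and $s\geq4$. Let $\nu_s(N)$ be the number of stems $n\leq N$ which contain a nonzero $p$-primary element of Adams filtration at most $s$. There are constants $c,c'>0$ such that, for all large $N$,
\[
c\,(\log N)^{\lfloor (s-1)/3\rfloor}\leq \nu_s(N)\leq c'\,(\log N)^{2s}.
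\]
\end{corollary}

An element $x$ is \emph{simple $\eta$-torsion} if $\eta x=0$. Such elements are the subject of \cite{BQ24}, and they play a role in the study of free circle actions on exotic spheres \cite{BQ26}. Our second theorem shows that every other element, whatever its stem, filtration, or height, gives rise to an infinite family. Here and below, $\eta_j$ and $\zeta_j$ denote \emph{arbitrary} elements detected by $h_1h_j$ and $h_0b_{j-1}$.

\begin{thmx}\label{MTb}
Let $x$ be an element of the $p$-primary stable stems.
\begin{enumerate}
\item Suppose $p=2$ and $\eta x\neq0$. Then $x\eta_j\neq0$ and $\af(x\eta_j)\leq\af(\eta x)+1$ for all large $j$.
\item Suppose $p$ is odd and $\alpha_1x$ is not divisible by $p$. Then, for all large $j$, the products $x\zeta_j$ are nonzero and of bounded Adams filtration.
\end{enumerate}
\end{thmx}

\begin{remark}
Freyd's generating hypothesis \cite{Fre66} (see \cite{MX26} for recent work) implies that every nonzero element generates an infinite ideal of $\pi_*S$. Theorem~\ref{MTb} proves this unconditionally for the elements it covers. We do not prove it for all elements. We also make no attempt to estimate the constant $C$.
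\end{remark}

There is a geometric application as well. By Kervaire--Milnor \cite{KM63}, the class $\eta_j$ is represented by a framed homotopy sphere $\Sigma_j$ of dimension $2^j$.

\begin{corollary}\label{cor:exotic}
For every $r$ there is a $C$ such that $\Sigma_{j_1}\times\dots\times\Sigma_{j_r}$ bounds no parallelizable manifold when $(j_1,\dots,j_r)$ is $C$-separated.
\end{corollary}

\subsection{Comparison with earlier work}

The way we construct elements is not new. It is Mahowald's use of Brown--Gitler spectra \cite{Mah77}, extended to odd primes by Cohen \cite{Coh81}, in the dual form given by Hunter and Kuhn \cite{HK99}. We apply it to several copies of $B\Z/p$ at once. The interaction of power operations with the Adams filtration goes back to D.~S.~Kahn, Milgram, and Bruner \cite{BMMS86}.

Our contribution is the proof that the resulting elements are nonzero. Their filtration is arbitrarily large, so the possible sources of differentials cannot be listed. We show instead that, near a highly $p$-divisible internal degree, the Adams $E_2$-page is a free module over its own low-degree part. Related phenomena in generic degrees, and the eventual behavior of $Sq^0$, have been studied by Nam \cite{Nam04} and Hung \cite{Hun05}; we prove the statement we need directly. We then transfer this freeness to the filtered sphere of \cite{GIKR22,Pst23}. The outcome is a multiplicative map from high stems to the stable cohomotopy of a small finite complex.

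\section{Methods}

From now on, $S$ denotes the $p$-complete sphere, $H=H\F$, and $D$ is Spanier--Whitehead duality. Let $B=\Sigma^\infty B\Z/p$, and let $M=S^1\cup_pe^2$ be its $2$-skeleton. Both main theorems follow from the next result.

\begin{thm}\label{thm:main}
Fix $r\geq1$ and $K\geq q$. There is a constant $C$ and, for each $C$-separated sequence $I=(j_1,\dots,j_l)$ with $1\leq l\leq r$, there are homomorphisms
\[
\Theta_I\colon\pi_{t_I+k}S\longrightarrow[\Sigma^kM^{\wedge l},S],\qquad 0\leq k\leq K,
\]
with the following properties.
\begin{enumerate}
\item Whenever the terms are defined, $\Theta_I(xy)=\pm x\Theta_I(y)$ for $x\in\pi_*S$, and
\[
\Theta_I(y_1\cdots y_l)=\pm\,\Theta_{j_1}(y_1)\wedge\dots\wedge\Theta_{j_l}(y_l).
\]
\item If $y\in\pi_{t_I+k}S$ and $\Theta_I(y)\neq0$, then $\af(y)\leq 2l+(k+2l+3)/q$. If the restriction $z\in\pi_{k+l}S$ of $\Theta_I(y)$ to the bottom cell is nonzero, then $\af(y)\leq\af(z)+l$.
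\item For each map $\xi\colon\Sigma^kB^{\wedge l}\to S$, there is an element $\xi_I\in\pi_{t_I+k}S$ such that $\pm\Theta_I(\xi_I)$ is the restriction of $\xi$ to $\Sigma^kM^{\wedge l}$. It maps to zero in $L_nS$ if $l$ is large enough in terms of $p$ and $n$.
\item If $p=2$, then $\Theta_j(\eta_j)$ generates $[M,S]\cong\Z/4$. If $p$ is odd, then $\Theta_j(\zeta_j)$ generates $[\Sigma^{q-3}M,S]\cong\Z/p$.
\end{enumerate}
\end{thm}

\subsection{Highly divisible internal degrees}

Let $A$ be the Steenrod algebra, and write $\Ext^{s,t}=\Ext_A^{s,t}(\F,\F)$. In this subsection we prove the following.

\begin{prop}\label{prop:kunneth}
Given $L$ and $N$, there is a $C$ such that the following multiplication maps are isomorphisms in cohomological degrees at most $L$:
\begin{enumerate}
\item $\Ext^{*,t}\otimes\Ext^{*,d}\to\Ext^{*,t+d}$, for $p^C\mid t$ and $0\leq d<N$;
\item $\Ext^{*,t_{j_1}}\otimes\dots\otimes\Ext^{*,t_{j_l}}\to\Ext^{*,t_I}$, for $I=(j_1,\dots,j_l)$ a $C$-separated sequence.
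\end{enumerate}
\end{prop}

\begin{notation}
If $p=2$, put $\cP=A$, $P^i=Sq^i$, and $\epsilon=1$. If $p$ is odd, put $\cP=A/(\beta)$ and $\epsilon=2$. Let $V\colon\cP\to\cP$ be the dual of the $p$-th power map. For a $\cP$-module $Y$, let $\Phi Y$ be its restriction along $V$, with degrees multiplied by $p$.

Let $K_n\subseteq\cP$ be the Hopf kernel of $V^n$. Let $\Lambda_n\subseteq A$ be the Hopf kernel of $A\to\cP\xrightarrow{V^n}\cP$. The inclusion $\Lambda_n\subseteq A$ is an equality in degrees below $p^n$. If $K_n$ acts trivially on $Y$, then sorting degrees modulo $p^n$ gives a splitting $Y=\bigoplus_{0\leq d<p^n}\Sigma^d\Phi^nY_d$.

A $\cP$-module is \emph{unstable} if it lies in degrees divisible by $\epsilon$ and $P^ix=0$ for $\epsilon i>|x|$. It is \emph{tame} if it has a finite filtration whose quotients are integer suspensions of finitely generated unstable modules.
\end{notation}

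Let $U\subset\F[u]$ be the span of the powers $u^{p^i}$, $i\geq0$, where $|u|=\epsilon$. There is an exact sequence
\begin{equation}\label{eq:U}
0\to\Phi U\to U\to\Sigma^\epsilon\F\to0 .
\end{equation}
We use two standard facts \cite[\S\S1.6, 1.8]{Sch94}. Submodules of finitely generated unstable modules are finitely generated. The free unstable module on a generator of degree $\epsilon k$ embeds in $U^{\otimes k}$. In particular, every finitely generated unstable module is a subquotient of a finite sum of modules $U^{\otimes k}$.

\begin{lemma}\label{lem:tame}
Tame modules are finitely generated. They are closed under subquotients, extensions, and tensor products. A module $Y$ is tame if and only if $\Phi Y$ is tame.
\end{lemma}

\begin{proof}
Finite generation and closure under subquotients and extensions follow from the definition and the first fact above. For tensor products, it suffices to show that $U^{\otimes k}$ is finitely generated. If $k\geq1$, the submodule $(\Phi U)^{\otimes k}$ is spanned by the decomposable elements $P^{|x|}x$. By \eqref{eq:U}, the quotient has a finite filtration by suspensions of modules $\Phi(U^{\otimes i})$ with $i<k$. By induction on $k$, the indecomposables of $U^{\otimes k}$ are finite-dimensional.

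The functor $\Phi$ preserves finitely generated unstable modules, and every submodule of $\Phi Y$ comes from a submodule of $Y$. If a suspension of $\Phi Y$ is unstable, then $Y$ lies in a single residue class of degrees modulo $\epsilon$, and there is a $c$ such that $P^ix=0$ in $Y$ whenever $\epsilon i>|x|+c$. Hence a suspension of $Y$ is unstable. This proves the last claim.
\end{proof}

\begin{lemma}\label{lem:tor}
If $Y$ is tame, then the $\cP$-module $\Tor_a^{K_n}(\F,Y)$ is tame for all $a$ and $n$. The $\cP$-module $\Tor_a^{\Lambda_n}(\F,\F)$ is also tame.
\end{lemma}

\begin{proof}
We begin with $T_a=\Tor_a^{K_1}(\F,\F)$. The algebra $K_1$ is the polynomial algebra on the Milnor primitives $P_i^0$, $i\geq1$, truncated at height $p$. Since $P_i^0u=u^{p^i}$, the connecting map of \eqref{eq:U} is an isomorphism $\Sigma^\epsilon T_1\cong\Phi U$.

If $p=2$, the cohomology of $K_1$ is generated by $H^1$. If $p$ is odd, it is generated by $H^1$ and $H^2$, and $H^2$ is naturally the sum of $\bigwedge^2H^1$ and the Frobenius twist of $H^1$ \cite[I.4]{Jan03}. Thus $T_2$ is built from $\Phi T_1$ and a submodule of $T_1^{\otimes2}$. At every prime, $T_a$ embeds in a finite sum of tensor products of tame modules, and so it is tame.

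Next let $Y$ be tame. Each $P_i^0$ acts on $U^{\otimes k}$ as a derivation, maps $U$ into $\Phi U$, and kills $\Phi U$. So the augmentation ideal $\overline K_1$ acts nilpotently on $U^{\otimes k}$, and hence on $Y$. The subspaces $\overline K_1^{\,i}Y$ are $\cP$-submodules because $K_1$ is normal. By the long exact sequence for $\Tor$, we may therefore assume that $K_1$ acts trivially on $Y$. Then $\Tor_a^{K_1}(\F,Y)\cong T_a\otimes Y$, which is tame.

The map $V$ identifies $K_{n+1}/\!/K_1$ with $K_n$. The first assertion now follows by induction on $n$, using Lemma~\ref{lem:tame} and the spectral sequence of $\cP$-modules
\[
\Tor_b^{K_{n+1}/\!/K_1}\big(\F,\Tor_a^{K_1}(\F,Y)\big)\Longrightarrow\Tor_{a+b}^{K_{n+1}}(\F,Y).
\]

If $p=2$, then $\Lambda_n=K_n$ and we are done. If $p$ is odd, then $\Lambda_0$ is exterior on $Q_0,Q_1,\dots$. The $A$-submodule of $H^*B$ generated by a class $e$ of degree one is an extension of $\Sigma\F$ by $U$, with $Q_ie=u^{p^i}$. As above, this gives $\Sigma\Tor_1^{\Lambda_0}(\F,\F)\cong U$. The cohomology of $\Lambda_0$ is generated in degree one, so $\Tor_a^{\Lambda_0}(\F,\F)$ embeds in $\Sigma^{-a}U^{\otimes a}$. The analogous spectral sequence for $\Lambda_n/\!/\Lambda_0=K_n$ completes the proof.
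\end{proof}

\begin{lemma}\label{lem:vanish}
Let $Y$ be a tame module concentrated in positive degrees, and let $s\geq0$. Then $\Ext_\cP^{s,t}(Y,\F)=0$ whenever $t$ is divisible by a sufficiently large power of $p$.
\end{lemma}

\begin{proof}
We use induction on $s$. Choose $n$ so that $Y$ is generated in degrees below $p^n$. The summand of $\Tor_a^{K_n}(\F,Y)$ in degrees divisible by $p^n$ has the form $\Phi^nY_a$. The module $Y_a$ lies in positive degrees, and it is tame by Lemmas~\ref{lem:tame} and~\ref{lem:tor}. Moreover $Y_0=0$, since $\F\otimes_{K_n}Y$ is generated in degrees strictly between $0$ and $p^n$.

For $p^n\mid t$, the Cartan--Eilenberg spectral sequence has the form
\[
\Ext_\cP^{s-a,\,t/p^n}(Y_a,\F)\Longrightarrow\Ext_\cP^{s,t}(Y,\F).
\]
The term with $a=0$ is zero. By induction, the terms with $1\leq a\leq s$ are zero when $t$ is sufficiently divisible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kunneth}]
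Let $\iota_n\colon\Ext_\cP^{s,t}(\F,\F)\to\Ext^{s,p^nt}$ be the ring map induced by $A\to\cP\xrightarrow{V^n}\cP$. Fix $n\geq0$ and $0\leq d<p^n$. We claim that, for sufficiently $p$-divisible $t$, the map
\begin{equation}\label{eq:claim}
\Ext_\cP^{*,t/p^n}(\F,\F)\otimes\Ext^{*,d}\to\Ext^{*,t+d},\qquad z\otimes x\mapsto\iota_n(z)x,
\end{equation}
is an isomorphism in cohomological degrees at most $L$.

The summand of $\Tor_a^{\Lambda_n}(\F,\F)$ in degrees congruent to $d$ modulo $p^n$ is $\Sigma^d\Phi^nY_a$, where $Y_a$ is tame and lies in nonnegative degrees. Since $d<p^n$, the degree zero part of $Y_a$ is dual to $\Ext^{a,d}$. Apply Lemma~\ref{lem:vanish} to the positive-degree submodule of $Y_a$. For $a+b\leq L$, the Cartan--Eilenberg spectral sequence of $\Lambda_n\subseteq A$ in internal degree $t+d$ then has
\[
E_2^{b,a}=\Ext_\cP^{b,t/p^n}(Y_a,\F)\cong\Ext_\cP^{b,t/p^n}(\F,\F)\otimes\Ext^{a,d}.
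\]
This is a spectral sequence of $\Ext_\cP(\F,\F)$-modules, and the classes coming from $\Ext^{a,d}$ are permanent cycles. Hence all differentials leaving total degrees at most $L$ vanish in this internal degree. So \eqref{eq:claim} is an isomorphism on associated graded groups, which proves the claim.

The case $d=0$ says that $\iota_n$ is an isomorphism in sufficiently divisible degrees. Taking $p^n\geq N$ now proves (1).

For (2), write $\iota_m=\iota_0\theta^m$, where $\theta$ is induced by $V$. By the cases $n=0,1$, there is a $C_0$ such that $\iota_0$ and $\theta$ are isomorphisms on $\Ext_\cP^{\leq L,t}(\F,\F)$ whenever $p^{C_0}\mid t$. The same then holds for every $\iota_m$. Put $t'=t_I-t_{j_1}$ and $m=j_1-C_0$. The maps $\iota_0\iota_m^{-1}$ identify the multiplication $\Ext^{*,t_{j_1}}\otimes\Ext^{*,t'}\to\Ext^{*,t_I}$ with
\[
\Ext^{*,t_{C_0}}\otimes\Ext^{*,t'/p^m}\to\Ext^{*,t_I/p^m}
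\]
in cohomological degrees at most $L$. Since $p^C$ divides $t'/p^m$, this is an isomorphism for large $C$, by (1) with $N=t_{C_0}+1$. Induction on $l$ gives (2).
\end{proof}

\subsection{Techniques}

Three tools carry Proposition~\ref{prop:kunneth} over to homotopy groups.

\begin{technique}[The filtered sphere]\label{T1}
Put $F^t=\operatorname{Tot}(\tau_{\geq t}H^{\wedge\bullet+1})$. These spectra form a complete filtered $E_\infty$-ring with $F^0=S$; see \cite{GIKR22,Pst23} and \cite[Appendix A]{BHS23}. Its graded pieces satisfy
\[
\pi_i\gr^tF=\Ext^{t-i,t}
\]
compatibly with products. In particular $\gr^0F=H$, and $\gr^tF$ has homotopy only in degrees $0,\dots,t$. An element of $\pi_iS$ has Adams filtration at least $s$ exactly when it lifts to $F^{i+s}$. If it is detected by $z\in\Ext^{s,i+s}$, then some lift maps to $z$ in $\gr^{i+s}F$.
\end{technique}

\begin{lemma}\label{lem:range}
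Let $X$ be a finite torsion spectrum with cells in dimensions $1,\dots,m$. If $d>m+(m+3)/q$, then $[X,F^d]=0$ and $[X,S]\to[X,S/F^d]$ is an isomorphism.
\end{lemma}

\begin{proof}
The Adams--Liulevicius vanishing line says that $\Ext^{s,s+i}=0$ for $0<i<qs-3$ \cite[Theorem 3.4.5]{Rav86}. Hence $\pi_i\gr^tF=0$ for $1\leq i\leq m$ and $t\geq d$. The filtration is complete and its graded pieces have finite homotopy groups, so $\pi_iF^d=0$ for $1\leq i\leq m$. This gives $[X,F^d]=0$ and $[X,\Sigma F^d]\subseteq H^1(X;\pi_0F^d)$.

No Adams differential leaves the $1$-stem, so $\pi_0F^d$ embeds in $\Z_p$. Since $X$ is torsion with cells in positive dimensions, $H^1(X;\pi_0F^d)=0$.
\end{proof}

\begin{technique}[Finite filtrations]\label{T2}
Fix $N\geq1$. We work with filtered spectra $X^0\leftarrow X^1\leftarrow\cdots$ such that $X^d=0$ for $d\geq N$. Their tensor product is Day convolution followed by the quotient by stage $N$. The functor $\gr$ to graded spectra with weights in $[0,N)$ is symmetric monoidal and preserves colimits. For $0\leq d\leq N$, put
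\[
R^d=F^d/F^N,\qquad W(t)^d=\Sigma^{-t}F^{t+d}/F^{t+N}.
\]
Then $R$ is a connective $E_\infty$-algebra, each $W(t)$ is an $R$-module, and there are associative products $W(t)\otimes_RW(t')\to W(t+t')$. Let $\Gamma=\gr R$. It is an augmented algebra over its weight zero part $H$.

For a $\Gamma$-module $X$, let $\tp X$ be the supremum of the degrees in which $X$ has homotopy, in any weight. Then
\begin{equation}\label{eq:top}
\tp(X\otimes_\Gamma X')\leq\tp X+\tp X'+2N .
\end{equation}
Indeed, the bar construction has filtration quotients $\Sigma^aX\otimes_H\overline\Gamma^{\otimes a}\otimes_HX'$. In weights below $N$, the spectrum $\overline\Gamma^{\otimes a}$ is zero for $a\geq N$, and its homotopy always lies in degrees below $N$.

The \emph{defect} of a map of $\Gamma$-modules is $\tp$ of its cofiber. If $f$ and $g$ have defect at most $e$, then so does $gf$. If $f$ and $gf$ have defect at most $e$, then $g$ has defect at most $e+1$.
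\end{technique}

We write $G(t)=\Sigma^{-t}\gr^tF$, placed in weight zero. Thus $\pi_{-s}G(t)=\Ext^{s,t}$. At $p=2$, we put $b_{j-1}=h_{j-1}^2$.

\begin{technique}[Brown--Gitler spectra]\label{T3}
Let $\alpha\in\pi_{q-1}F^q$ lift $\eta$ if $p=2$, and $\alpha_1$ if $p$ is odd. Let $D_{2,n}$ be the $n$-th extended power for the little $2$-cubes operad. For $j\geq2$, put
\[
X_j=\Sigma^{-t_j}D_{2,\,t_j/q}(S^{q-1}).
\]
The $E_2$-structure on the graded ring $\bigoplus_tF^t$ extends $\alpha$ to maps
\[
\phi_j\colon X_j\to\Sigma^{-t_j}F^{t_j}.
\]
The spectrum $DX_j$ is a dual Brown--Gitler spectrum. Its top homology group is one-dimensional, in degree $m_j=\epsilon p^{j-1}$. For every space $Z$, every class in $\widetilde H_{m_j}(Z;\F)$ is the image of a fixed top class under some map $DX_j\to\Sigma^\infty Z$. See \cite{BG73,BP78} for $p=2$, \cite{CMM78,Coh81} for odd $p$, and \cite{HK99,HK00} for a treatment of all primes.
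\end{technique}

\begin{lemma}\label{lem:BG}
The following hold.
\begin{enumerate}
\item The homology of $X_j$ lies in negative degrees. The groups $H_{-1}X_j$ and $H_{-2}X_j$ are one-dimensional, and $\phi_j$ maps them onto the spans of $h_j$ and $b_{j-1}$ in $\pi_*G(t_j)$.
\item There are maps $M\xrightarrow{i_j}DX_j\xrightarrow{g_j}B$ whose composite is the inclusion. The map $i_j$ is an isomorphism on $H_1$ and $H_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The homology of the free $E_2$-algebra on $S^{q-1}$ is computed in \cite[III]{CLM76}. Let $Q$ be the top operation. At $p=2$, the homology is polynomial on the iterates of $Q$ applied to the fundamental class $x$. At odd primes, it is exterior on these classes, tensored with the polynomial algebra on the classes $\beta Q\cdots Qx$. An iterate of $Q$ on $x$ which belongs to $\gr^tF$ has dimension $t-1$, and the corresponding class $\beta Q\cdots Qx$ has dimension $t-2$. So $H_{-1}X_j$ is spanned by an iterate of $Q$. The group $H_{-2}X_j$ is spanned by the square of the preceding iterate if $p=2$, and by $\beta Q$ of the preceding iterate if $p$ is odd.

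The graded $E_\infty$-algebra $\gr F$ is the totalization of the cosimplicial graded commutative algebra $\pi_*H^{\wedge\bullet+1}$. It is therefore the cobar complex with its usual $E_\infty$-structure, and its power operations are the Steenrod operations on $\Ext$. On $h_i$, the operation $Q$ is, up to a unit, $P^0$ (or $Sq^0$). Statement (1) follows from the formulas $P^0h_i=h_{i+1}$ and, for odd $p$, $\beta P^0h_i=\pm b_i$ \cite{Liu62,May70}.

For (2), use Technique~\ref{T3} to choose $g_j\colon DX_j\to B$ which is nonzero on $H_{m_j}$. If $e$ generates $H^1B$, then the generator of $H^{m_j}B$ is obtained from $\beta e$ by Steenrod operations. So $g_j^*e$ and $g_j^*\beta e$ are nonzero. By (1), the map $g_j$ restricts to an equivalence between the $2$-skeleta of minimal cell structures. Its inverse gives $i_j$.
\end{proof}

\subsection{The detection maps}

Fix $r$ and $K$ as in Theorem~\ref{thm:main}. Choose
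\[
N>K+2r+(K+2r+3)/q,\qquad L=3rN+2,
\]
and let $C\geq2$ be given by Proposition~\ref{prop:kunneth}. For $p^C\mid t$, consider the multiplication map
\[
\kappa_t\colon G(t)\otimes_H\Gamma\to\gr W(t).
\]
In weight $d$, it is an isomorphism on $\pi_{d-s}$ for $s\leq L$. So its defect is at most $N-L$. Its source and target both have $\tp$ at most $N$.

\begin{lemma}\label{lem:mu}
Let $I$ be $C$-separated of length $l\leq r$. The product
\[
\mu_I\colon W(t_{j_1})\otimes_R\dots\otimes_RW(t_{j_l})\to W(t_I)
\]
is an isomorphism on $\pi_k$ of every stage, for all $k\geq0$.
\end{lemma}

\begin{proof}
Let $f$ be the tensor product over $\Gamma$ of the maps $\kappa_{t_{j_i}}$. Changing one factor at a time and using \eqref{eq:top}, we see that $f$ has defect at most $N-L+3(l-1)N$. The composite $(\gr\mu_I)f$ can also be written as
\[
G(t_{j_1})\otimes_H\dots\otimes_HG(t_{j_l})\otimes_H\Gamma\to G(t_I)\otimes_H\Gamma\xrightarrow{\kappa_{t_I}}\gr W(t_I).
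\]
Both of these maps have defect at most $N-L$, the first by Proposition~\ref{prop:kunneth}(2). Hence $\gr\mu_I$ has defect at most $3rN-L=-2$. Each stage of the cofiber of $\mu_I$ is a finite extension of its graded pieces, so its homotopy lies in degrees at most $-2$.
\end{proof}

\begin{lemma}\label{lem:rho}
For $j\geq C$, there is an $R$-module map $\rho_j\colon W(t_j)\to DM\wedge R$ such that the composite
\[
X_j\wedge R\xrightarrow{\phi_j}W(t_j)\xrightarrow{\rho_j}DM\wedge R
\]
is $Di_j\wedge R$.
\end{lemma}

\begin{proof}
Let $Z$ be the cofiber of the first map. It suffices to show that $[Z,\Sigma DM\wedge R]_R=0$.

Let $\underline H$ be the $R$-algebra which is $H=F^0/F^1$ in stage zero and vanishes in the other stages. Then $\gr(Z\otimes_R\underline H)$ is the cofiber of the composite
\[
X_j\wedge H\to G(t_j)\to\gr W(t_j)\otimes_\Gamma H .
\]
We have $\Ext^{0,t_j}=0$, $\Ext^{1,t_j}=\F\{h_j\}$, and $b_{j-1}\neq0$. So Lemma~\ref{lem:BG} shows that the first map is bijective on homotopy in degrees at least $-1$ and injective in degree $-2$. Its defect is at most $-2$. The second map is $\kappa_{t_j}\otimes_\Gamma H$, which has defect at most $3N-L\leq-2$ by \eqref{eq:top}.

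A filtered $H$-module is a finite extension of the free objects on its graded pieces. Thus $Z\otimes_R\underline H$ is a finite extension of free $\underline H$-modules on generators of degree at most $-2$. If $Y$ is an $\underline H$-module whose homotopy lies in a single degree $i\geq-1$, it follows that
\[
[Z,Y]_R=[Z\otimes_R\underline H,Y]_{\underline H}=0 .
\]

The homotopy of $\Sigma DM\wedge R$ lies in finitely many degrees, all at least $-1$. The kernel of $\pi_0R\to\pi_0\underline H$ is generated in positive stages, so it is a nilpotent ideal. We may therefore refine the Postnikov tower of $\Sigma DM\wedge R$ to a finite tower of $R$-modules whose layers are modules $Y$ as above. This proves the required vanishing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $t=t_I$. The spectrum $S/F^t$ has no homotopy in degrees $t$ and above, so $\pi_{t+k}F^t\cong\pi_{t+k}S$. Let $W_I=W(t_{j_1})\otimes_R\dots\otimes_RW(t_{j_l})$. We define $\Theta_I$ to be the composite
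\begin{align*}
\pi_{t+k}S\cong\pi_{t+k}F^t&\longrightarrow\pi_kW(t)^0\xrightarrow{\ \mu_I^{-1}\ }\pi_kW_I^0\\
&\xrightarrow{\ \rho_{j_1}\otimes\dots\otimes\rho_{j_l}\ }\pi_k(DM^{\wedge l}\wedge R^0)\cong[\Sigma^kM^{\wedge l},S].
\end{align*}
Here $\mu_I$ is inverted by Lemma~\ref{lem:mu}, and the last isomorphism is Lemma~\ref{lem:range}.

(1) Every arrow is induced by a map of spectra or is the inverse of such a map. This gives linearity. The image of $y_1\cdots y_l$ in $W(t)$ is $\mu_I$ applied to the tensor product of the images of the $y_i$. This gives the product formula.

(2) Suppose $\Theta_I(y)\neq0$, and put $s=\af(y)$. Then $y$ lifts to $F^{t+k+s}$. We must have $k+s<N$, since otherwise $y$ would map to zero in $W(t)^0$. Lemma~\ref{lem:mu} holds in every stage, so $\Theta_I(y)$ lifts to $DM^{\wedge l}\wedge R^{k+s}$. As a map to $S$, it therefore vanishes in $S/F^{k+s}$ and lifts to $F^{k+s}$. Lemma~\ref{lem:range} with $m=k+2l$ gives
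\[
k+s\leq k+2l+(k+2l+3)/q,
\]
which is the first inequality. The restriction $z\in\pi_{k+l}S$ also lifts to $F^{k+s}$, so $\af(z)\geq s-l$.

(3) By duality, $\xi\circ(g_{j_1}\wedge\dots\wedge g_{j_l})$ is an element of $\pi_k(X_{j_1}\wedge\dots\wedge X_{j_l})$. Let $\xi_I\in\pi_{t+k}F^t$ be its image under the product of the maps $\phi_{j_i}$. By Lemma~\ref{lem:rho}, the class $\pm\Theta_I(\xi_I)$ is
\[
\xi\circ(g_{j_1}i_{j_1}\wedge\dots\wedge g_{j_l}i_{j_l}).
\]
This is the restriction of $\xi$, by Lemma~\ref{lem:BG}(2).

Let $E$ be a Morava $E$-theory of height $n$, and let $\overline E$ be the fiber of $L_nS\to E$. By the Hopkins--Ravenel theorem \cite[Chapter 8]{Rav92}, in the form given in \cite{Mat16}, the map $\overline E^{\wedge l}\to L_nS$ is null for large $l$. The class $\alpha$ has odd degree, so it vanishes in the $E_\infty$-ring $E$. Hence each map $\Sigma^{t_j}X_j\to S\to E$ is null, and $\Sigma^{t_j}X_j\to L_nS$ lifts to $\overline E$. So the image of $\xi_I$ in $L_nS$ factors through $\overline E^{\wedge l}$.

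(4) Let $y$ be $\eta_j$ or $\zeta_j$, so that $k=0$ or $k=q-3$, respectively. It is detected by $az$, where $a\in\Ext^{1,q}$ detects $\alpha$, and $z$ is $h_j$ or $b_{j-1}$. Thus $y$ lifts to $\pi_kW(t_j)^q$ with image $az$ in the associated graded. By Lemmas~\ref{lem:BG} and~\ref{lem:rho}, the class $\rho_j(z)\in H_*DM$ is nonzero. Since $\gr\rho_j$ is $\Gamma$-linear, the resulting element of $\pi_k(DM\wedge R^q)$ has nonzero image $\pm\rho_j(z)\otimes a$ in the $\F$-vector space $\pi_k(DM\wedge\gr^qF)$. So it is not divisible by $p$.

The spectrum $R^0/R^q$ has homotopy only in degree zero. Hence $\pi_k(DM\wedge R^q)\cong\pi_k(DM\wedge R^0)$, and $\Theta_j(y)$ is not divisible by $p$. Finally, $DM=\Sigma^{-2}S/p$, so the target of $\Theta_j$ is $\pi_2(S/2)\cong\Z/4$ or $\pi_{q-1}(S/p)\cong\Z/p$. Therefore $\Theta_j(y)$ is a generator.
\end{proof}

\subsection{Maps out of classifying spaces}

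To apply Theorem~\ref{thm:main}(3), we need maps out of $B^{\wedge r}$ which remain nonzero on $M^{\wedge r}$. They are supplied by $K$-theory.

\begin{lemma}\label{lem:two}
Let $p=2$, and let $\lambda\colon B\to S$ be the reduced transfer. The restriction $\lambda|_M$ generates $[M,S]$ and is $\eta$ on the bottom cell. All of its smash powers are nonzero.
\end{lemma}

\begin{proof}
In complex $K$-theory, $\lambda^*(1)=\ell-1$, where $\ell$ is the line bundle of the sign representation. This class generates $\widetilde K^0(\mathbb{RP}^2)\cong\Z/2$. So $\lambda|_M$ is not divisible by $2$ in $[M,S]\cong\Z/4$. It is thus a generator, and a generator restricts to $\eta$ on the bottom cell. The class $\ell-1$ remains nonzero in $K(1)^0M$, because $K(1)=KU/2$. The last claim follows from the K\"unneth isomorphism for $K(1)$.
\end{proof}

For odd $p$, let $\bar\alpha_m\in\pi_{mq-1}S$ be the image of a generator of $\pi_{mq-1}\mathrm U$ under the complex $J$-homomorphism. It generates a nonzero cyclic direct summand \cite{Ada66}, so it is not divisible by $p$.

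\begin{lemma}\label{lem:odd}
Let $p$ be odd, and suppose $m(p-1)>r$. There is a map $\xi(m)\colon\Sigma^{mq-2r-1}B^{\wedge r}\to S$ whose restriction is the composite
\[
\Sigma^{mq-2r-1}M^{\wedge r}\to S^{mq-1}\xrightarrow{\bar\alpha_m}S,
\]
where the first map is the collapse onto the top cell. This composite is nonzero.
\end{lemma}

\begin{proof}
Let $\ell$ be the line bundle on $B\Z/p$ whose restriction to $S^1\cup_pe^2$ is pulled back from the Hopf bundle on $S^2$. Put $i=m(p-1)-r\geq1$. The external product of the Bott class of $S^{2i}$ with $r$ copies of $\ell-1$ is classified by a map of spaces
\[
S^{2i-1}\wedge(B\Z/p)^{\wedge r}\to\mathrm U .
\]
Composing with the complex $J$-homomorphism defines $\xi(m)$. On the smash product of the $2$-skeleta, this $K$-theory class is pulled back from the Bott class of the top cell. This identifies the restriction.

By duality, the restriction is the image of $\bar\alpha_m$ under the unit $S\to(S/p)^{\wedge r}$. Since $p$ is odd, $S/p$ has a unital multiplication. Multiplying the factors sends this class to the reduction of $\bar\alpha_m$ in $\pi_*(S/p)$, which is nonzero.
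\end{proof}

\section{Summary table}

Table~\ref{tab} collects the families. In each row, $I=(j_1,\dots,j_r)$ is $C$-separated, or $j\geq C$, for a constant $C$ depending on $p$, $r$, $m$, and $|x|$. We abbreviate $\eta_I=\eta_{j_1}\cdots\eta_{j_r}$.

The fourth column describes the value of $\Theta$ up to a unit. An entry marked ``bottom'' is its restriction to the bottom cell. An entry marked ``top'' is a class on the top cell from which it is pulled back. These entries follow from parts (1), (3), and (4) of Theorem~\ref{thm:main}, and they are nonzero by Lemmas~\ref{lem:two} and~\ref{lem:odd} or by the stated hypothesis. The last column then follows from part (2).

\begin{table}[ht]
\caption{Nonzero families of bounded Adams filtration}\label{tab}
\small
\begin{tabular}{lllll}
\toprule
Element & Hypothesis & Stem & Value of $\Theta$ & $\af$ at most\\
\midrule
\multicolumn{5}{l}{$p=2$}\\
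$(\lambda^{\wedge r})_I$ & none & $t_I$ & $(\lambda|_M)^{\wedge r}$ & $3r+1$\\
$\eta_I$ & none & $t_I$ & $(\lambda|_M)^{\wedge r}$ & $3r+1$\\
$x\eta_I$ & $\eta^rx\neq0$ & $t_I+|x|$ & $\eta^rx$, bottom & $\af(\eta^rx)+r$\\
\midrule
\multicolumn{5}{l}{$p$ odd}\\
$\xi(m)_I$ & $m(p-1)>r$ & $t_I+mq-2r-1$ & $\bar\alpha_m$, top & $2r+m$\\
$x\zeta_j$ & $\alpha_1x\notin p\pi_*S$ & $t_j+q-3+|x|$ & $\alpha_1x$, top & $3+(|x|+2)/q$\\
\bottomrule
\end{tabular}
\end{table}

\begin{proof}[Proof of Theorem~\ref{MT}]
If $p=2$, take $k=0$ and $\omega_I=(\lambda^{\wedge r})_I$. If $p$ is odd, take $m=\lfloor r/(p-1)\rfloor+1$, $k=mq-2r-1$, and $\omega_I=\xi(m)_I$. The first and fourth rows of Table~\ref{tab} show that $\omega_I$ is nonzero and give the bound on its filtration. The vanishing in $L_nS$ is part of Theorem~\ref{thm:main}(3). The statement about $\tmf$ follows, because $p$-locally $\pi_*\tmf$ injects into the homotopy of the $E(2)$-local spectrum $\mathrm{TMF}$.
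\end{proof}

\begin{proof}[Proof of Theorem~\ref{MTb}]
Part (1) is the third row of Table~\ref{tab} with $r=1$. For part (2), Theorem~\ref{thm:main} shows that $\Theta_j(x\zeta_j)$ is a unit multiple of the reduction of $\alpha_1x$ in $\pi_*(S/p)$. This reduction is nonzero by hypothesis, and the last row of the table gives the filtration bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Apply Theorem~\ref{MT} with $r=\lfloor(s-1)/3\rfloor$, so that $\af(\omega_I)\leq3r+1\leq s$. Different sequences $I$ give different stems. For large $N$, the number of $C$-separated sequences with $t_I+k\leq N$ is at least a positive constant times $(\log N)^r$.

For the upper bound, the May $E_1$-page has $O((\log N)^2)$ algebra generators in stems at most $N$, each of filtration at least one \cite[\S3.2]{Rav86}. So it has $O((\log N)^{2s})$ monomials of filtration at most $s$ in this range.
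\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exotic}]
Let $Y=\Sigma_{j_1}\times\dots\times\Sigma_{j_r}$. We must show that no stable framing of $Y$ is null-bordant. The product framing represents $\eta_I$, which is nonzero of filtration at most $3r+1$ by the second row of Table~\ref{tab}. Up to orientation, any other framing is obtained by twisting with a based map $g\colon Y\to SO$. It represents the composite
\[
S^{t_I}\to\Sigma^\infty Y_+\xrightarrow{J(g)}S,
\]
where the first map is the Pontryagin--Thom collapse for the product framing.

The collapse maps from $Y$ onto smash products of its factors split $\Sigma^\infty Y$ as a wedge of spheres of dimension at least $2^C$. Since $SO$ is an infinite loop space, $g$ is homotopic to a product of maps which factor through these spheres. Hence $J(g)-1$ lies in the ideal of $\pi^0(Y_+)$ generated by pullbacks of elements in the image of $J$ in stems at least $2^C$. The $2$-primary Adams filtration of such elements tends to infinity with the stem \cite{DM89}. For large $C$, twisting therefore changes $\eta_I$ by an element of filtration greater than $3r+1$, and the result is still nonzero.
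\end{proof}

\begin{thebibliography}{BMMS86}

\bibitem[Ada66]{Ada66} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966).

\bibitem[BBQ24]{BBQ24} P.~Bhattacharya, I.~Bobkova, and J.~D. Quigley, \emph{New infinite families in the stable homotopy groups of spheres}, preprint (2024).

\bibitem[BG73]{BG73} E.~H. Brown and S.~Gitler, \emph{A spectrum whose cohomology is a certain cyclic module over the Steenrod algebra}, Topology 12 (1973).

\bibitem[BHS23]{BHS23} R.~Burklund, J.~Hahn, and A.~Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023).

\bibitem[BMMS86]{BMMS86} R.~R. Bruner, J.~P. May, J.~E. McClure, and M.~Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

\bibitem[BMQ23]{BMQ23} M.~Behrens, M.~Mahowald, and J.~D. Quigley, \emph{The $2$-primary Hurewicz image of tmf}, Geom. Topol. 27 (2023).

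\bibitem[BP78]{BP78} E.~H. Brown and F.~P. Peterson, \emph{On the stable decomposition of $\Omega^2S^{r+2}$}, Trans. Amer. Math. Soc. 243 (1978).

\bibitem[BQ24]{BQ24} I.~Bobkova and J.~D. Quigley, \emph{New simple $\eta$-torsion families of elements in the stable stems}, preprint (2024).

\bibitem[BQ26]{BQ26} T.~Bauer and J.~D. Quigley, \emph{Infinite families of very exotic spheres with free $S^1$- and $S^3$-actions}, arXiv:2603.23241.

\bibitem[CD25]{CD25} C.~Carrick and J.~M. Davies, \emph{On periodic families in the stable stems of height two}, preprint (2025).

\bibitem[CLM76]{CLM76} F.~R. Cohen, T.~J. Lada, and J.~P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem[CMM78]{CMM78} F.~R. Cohen, M.~Mahowald, and R.~J. Milgram, \emph{The stable decomposition for the double loop space of a sphere}, Proc. Sympos. Pure Math. 32, part 2 (1978).

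\bibitem[Coh81]{Coh81} R.~L. Cohen, \emph{Odd primary infinite families in stable homotopy theory}, Mem. Amer. Math. Soc. 242 (1981).

\bibitem[DM89]{DM89} D.~M. Davis and M.~Mahowald, \emph{The image of the stable $J$-homomorphism}, Topology 28 (1989).

\bibitem[Fre66]{Fre66} P.~Freyd, \emph{Stable homotopy}, Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966.

\bibitem[GIKR22]{GIKR22} B.~Gheorghe, D.~C. Isaksen, A.~Krause, and N.~Ricka, \emph{$\mathbb C$-motivic modular forms}, J. Eur. Math. Soc. 24 (2022).

\bibitem[HK99]{HK99} D.~J. Hunter and N.~J. Kuhn, \emph{Mahowaldean families of elements in stable homotopy groups revisited}, Math. Proc. Cambridge Philos. Soc. 127 (1999).

\bibitem[HK00]{HK00} D.~J. Hunter and N.~J. Kuhn, \emph{Characterizations of spectra with $\mathcal U$-injective cohomology which satisfy the Brown--Gitler property}, Trans. Amer. Math. Soc. 352 (2000).

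\bibitem[Hun05]{Hun05} N.~H.~V. Hung, \emph{The cohomology of the Steenrod algebra and representations of the general linear groups}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[Jan03]{Jan03} J.~C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[KM63]{KM63} M.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. 77 (1963).

\bibitem[Liu62]{Liu62} A.~Liulevicius, \emph{The factorization of cyclic reduced powers by secondary cohomology operations}, Mem. Amer. Math. Soc. 42 (1962).

\bibitem[Mah77]{Mah77} M.~Mahowald, \emph{A new infinite family in ${}_2\pi_*^s$}, Topology 16 (1977).

\bibitem[Mat16]{Mat16} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).

\bibitem[May70]{May70} J.~P. May, \emph{A general algebraic approach to Steenrod operations}, Lecture Notes in Math. 168, Springer, 1970.

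\bibitem[Min95]{Min95} N.~Minami, \emph{The Adams spectral sequence and the triple transfer}, Amer. J. Math. 117 (1995).

\bibitem[MX26]{MX26} S.~Ma and Z.~Xu, \emph{Generating hypotheses along the motivic deformation}, arXiv:2609.15253.

\bibitem[Nam04]{Nam04} T.~N. Nam, \emph{$\mathcal A$-g\'en\'erateurs g\'en\'eriques pour l'alg\`ebre polynomiale}, Adv. Math. 186 (2004).

\bibitem[Pst23]{Pst23} P.~Pstr\c{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023).

\bibitem[Rav86]{Rav86} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[Rav92]{Rav92} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton, 1992.

\bibitem[Sch94]{Sch94} L.~Schwartz, \emph{Unstable modules over the Steenrod algebra and Sullivan's fixed point set conjecture}, Univ. of Chicago Press, 1994.

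\end{thebibliography}

\end{document}
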